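\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Fr}{\mathrm{Fr}}
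\newcommand{\an}{\mathrm{an}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ch}{char}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\newtheorem{thm}[lem]{Theorem}

\begin{document}

\title{Congruences and the Birch and Swinnerton-Dyer conjecture
for newform quotients of analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_f$ be the quotient of $J_0(N)$, of any dimension, attached to a newform $f$. Let $K$ be a quadratic imaginary field of discriminant other than $-3$ and $-4$, in which the prime factors of $N$ split and over which the $L$-function of $f$ has a simple zero at $s=1$. When $A_f$ is an elliptic curve, Agashe showed that certain integers of congruence, which divide the order of the Shafarevich-Tate group of $A_f$ over $K$ by visibility, also divide its Birch and Swinnerton-Dyer conjectural order. We show that in every dimension the \emph{whole} order of this group divides the conjectural order. No prime is excluded, and nothing is assumed about the level, torsion, multiplicity one or Galois images. We also show that the validity of the Birch and Swinnerton-Dyer formula at a prime above $p$ passes between congruent newforms, if $p$ splits in $K$ or if $p$ is odd and the residual representation is irreducible.
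\end{abstract}

\section{Introduction and results}

Mazur's theory of visibility (see \cite{CM}, \cite{AS}) turns congruences between newforms into elements of Shafarevich-Tate groups. The Birch and Swinnerton-Dyer (BSD) conjecture predicts the orders of these groups, so every element found in this way ought to be accounted for in the prediction. Agashe~\cite{Ag1} confirmed this for certain congruences between an elliptic curve of analytic rank one and a curve of the same conductor and larger rank (see also~\cite{Ag2}). For elliptic curves over $\Q$ of analytic rank at most one, a proof of the entire BSD formula has since been announced by OpenAI~\cite{OA}. For newform quotients of higher dimension the formula is open. In this article we prove one of its two divisibilities, at all primes, for newform quotients of analytic rank one over a Heegner field. In particular, the conjectural order accounts for everything that visibility can produce. We then use congruences to transport the exact formula from one newform to another.

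Let $f=\sum a_nq^n$ be a newform of weight $2$ on $\Gamma_0(N)$. Let $\Q_f$ be its coefficient field, of degree $d$, and $\OO_f$ the full ring of integers of $\Q_f$. Write $J=J_0(N)$, and let $A_f$ be the associated quotient of $J$. Let $K$ be a quadratic imaginary field of discriminant $D\ne-3,-4$ in which every prime factor of $N$ splits, and fix an ideal $\NN$ with $\OO_K/\NN\cong\Z/N\Z$. For $m$ prime to $N$, let $x_m\in X_0(N)(K[m])$ be the usual Heegner point of conductor $m$, where $K[m]$ is the ring class field. Let $P\in J(K)$ be the trace of $(x_1)-(\infty)$.

\emph{We assume throughout that $L(f/K,s)$ has a simple zero at $s=1$.} By the Gross-Zagier formula (\cite{GZ}, and \cite{CST} for even $D$), the image of $P$ in $A_f$ has infinite order. Hence $A_f(K)$ has rank $d$ and $\Sha(A_f/K)$ is finite (\cite{KL}, \cite[Thm.~3.2]{Ne1}). For $A$ isogenous to $A_f$, the \emph{conjectural order} $\Sha_\an(A/K)$ is defined by
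\[
\frac{L^{(d)}(A/K,1)}{d!}=
\frac{\Omega_A\cdot R_A\cdot\prod_v c_v(A)}
{|D|^{d/2}\,|A(K)_\tor|\,|A^\vee(K)_\tor|}\cdot\Sha_\an(A/K).
\]
Here $R_A$ is the regulator over $K$, and $\Omega_A=\int_{A(\C)}|\omega\wedge\bar\omega|$ for a generator $\omega$ of the invariant $d$-forms on the N\'eron model $\cA/\Z$. For a finite place $v$ of $K$, the integer $c_v(A)$ is the order of the group $\Phi_v$ of rational components at $v$. The ratio $\Sha_\an(A/K)/|\Sha(A/K)|$ is an isogeny invariant \cite[Thm.~I.7.3]{Mi}.

By a \emph{model} of $f$ we mean an abelian variety $A/\Q$ isogenous to $A_f$, with an action of $\OO_f$ and a Hecke equivariant surjection $\pi:J\to A$. If $d=1$, the optimal curve is a model. Put $y=\pi(P)$. Let $\partial\in\Lie\cA$ be the image of the tangent vector $d/dq$ to $X_0(N)$ at $\infty$. The index $c_A=[\Lie\cA:\OO_f\partial]$ generalizes the Manin constant. For a prime $\lambda$ of $\OO_f$, let $\len_\lambda$ denote the length at $\lambda$, and put
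\begin{equation}\label{eq:delta}
\delta_\lambda(f)=2\len_\lambda\frac{A(K)}{\OO_fy}
-2\len_\lambda\frac{\Lie\cA}{\OO_f\partial}
-\sum_v\len_\lambda\Phi_v-\len_\lambda\Sha(A/K).
\end{equation}
Changing $\NN$ changes $y$ by a sign and a torsion point, and so does not affect $\delta_\lambda(f)$.

\begin{lem}\label{lem:order}
For every model, $[A(K):\OO_fy]^2=c_A^2\cdot\prod_vc_v(A)\cdot\Sha_\an(A/K)$. Consequently
\[
\Sha_\an(A/K)/|\Sha(A/K)|=\prod_\lambda|\OO_f/\lambda|^{\delta_\lambda(f)}.
\]
The integers $\delta_\lambda(f)$ do not depend on the model.
\end{lem}

\begin{proof}
Fix a prime $p$. As $\Q_f$ is totally real, a polarization of $A$ over $\Q$ is $\OO_f$-linear. It gives an alternating form on each rank two module $T_\lambda A$, so its kernel is $A[\mathfrak a]$ for an ideal $\mathfrak a$. Multiplying by a suitable totally positive element of $\mathfrak a^{-1}$, we get a polarization $\mu$ of degree prime to $p$.

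For a real embedding $\sigma$ of $\Q_f$, let $\omega_\sigma$ be the differential on $A$ that pulls back to $f^\sigma dq/q$, and let a subscript $\sigma$ on a point denote its $\sigma$-component. The Gross-Zagier formula says that
\[
|D|^{1/2}L'(f^\sigma/K,1)=\|\pi^*\omega_\sigma\|^2\,\langle P_\sigma,P_\sigma\rangle
=\|\omega_\sigma\|_\mu^2\,\langle y_\sigma,\mu y_\sigma\rangle .
\]
Here heights are taken over $K$, $\|\eta\|^2=\int_{X_0(N)(\C)}|\eta\wedge\bar\eta|$, and $\|\cdot\|_\mu$ is the corresponding norm defined by $\mu$. The second equality holds because the passage from $J$ to $A$ divides the first factor by $\sigma(\pi\pi^\vee\mu)$ and multiplies the second by it. If $d_f$ is the discriminant of $\Q_f$, then computing with a $\Z$-basis of $\OO_f$ gives
\[
\prod_\sigma\|\omega_\sigma\|_\mu^2=\frac{d_f\,\Omega_A}{c_A^2\sqrt{\deg\mu}},\qquad
d_f\prod_\sigma\langle y_\sigma,\mu y_\sigma\rangle
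=R_A\,\frac{[A(K):\OO_fy]\,[A^\vee(K):\OO_f\mu y]}{|A(K)_\tor|\,|A^\vee(K)_\tor|}.
\]
Thus $\Sha_\an(A/K)$ is a positive rational number, and the two sides of the first formula have the same $p$-part. Since $p$ is arbitrary, they are equal.

Any two models map to a third by $\OO_f$-linear isogenies compatible with the maps from $J$. Such an isogeny is a composite of isogenies with primary kernels. One with $\lambda$-primary kernel can change only $\delta_\lambda(f)$, and it does not change the product in the lemma.
\end{proof}

The second part of the BSD conjecture for $A_f$ over $K$ therefore takes the following form (cf.~\cite[\S V.2]{GZ}).

\begin{conj}[Birch and Swinnerton-Dyer, Gross-Zagier]\label{conj}
\begin{equation}\label{eq:gz}
[A(K):\OO_fy]^2\stackrel{?}{=}c_A^2\cdot\prod_vc_v(A)\cdot|\Sha(A/K)|.
\end{equation}
\end{conj}

We call the equality $\delta_\lambda(f)=0$ the \emph{$\lambda$-part} of the conjecture.

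The main theorem of \cite{Ag1} concerns optimal elliptic curves $E=A_f$ and $F=A_g$ of conductor $N$, where $F(\Q)$ has rank more than one. It says that $r$ divides $[E(K):\Z y]$ under three conditions: $f$ and $g$ are congruent modulo $r$, and modulo no higher power of a prime factor of $r$; multiplicity one holds at the relevant maximal ideals; and $r$ is prime to the order of a certain torsion group. The first two conditions serve to show that $E^\vee[r]=F^\vee[r]$ in $J$. We note first that the third is unnecessary, and that the condition on the rank can be weakened to an analytic one.

\begin{prop}\label{prop:easy}
Let $E=A_f$ and $F=A_g$ be optimal elliptic curves of conductor $N$. If $E^\vee[r]=F^\vee[r]$ in $J$ and $L'(g/K,1)=0$, then $r$ divides $[E(K):\Z y]$.
\end{prop}

\begin{proof}
By Cartier duality, $J[r]\to E[r]$ and $J[r]\to F[r]$ are surjective with the same kernel. The resulting isomorphism $E[r]\cong F[r]$ matches the Kummer classes of the two images of $P$. The image in $F$ is torsion by the Gross-Zagier formula. So both classes are killed by $t=|F(K)_\tor/rF(K)_\tor|=|E(K)[r]|$, and $ty\in rE(K)$. Hence $r$ divides $t$ times the index of $y$ in $E(K)/E(K)_\tor$, and this product divides $[E(K):\Z y]$.
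\end{proof}

Our main result replaces $r$ by the entire right side of (\ref{eq:gz}), in any dimension.

\begin{thm}\label{thm:main}
We have $\delta_\lambda(f)\ge0$ for every prime $\lambda$ of $\OO_f$. Hence $\Sha_\an(A_f/K)$ is an integer, and it is divisible by $|\Sha(A_f/K)|$. For every model $A$, the right side of (\ref{eq:gz}) divides the left side.
\end{thm}

The proof is in Section~\ref{sec:proofs}. For congruences with forms of larger rank, the theorem gives a power of $r$ that grows with the rank, and the two levels need not agree.

\begin{cor}\label{cor:vis}
Let $A$ be a model of $f$, and $B$ a model of a newform $g$ of any level $N'$ such that $B(K)$ has rank $\rho\ge1$ over $\OO_g$. Suppose that $A[\mathfrak a]\cong B[\mathfrak b]$ as $\Gal(\overline\Q/\Q)$-modules, for ideals $\mathfrak a$ and $\mathfrak b$ of norm $r$. If $r$ is prime to $2NN'\prod_vc_v(B)$, then $r^{\rho-1}$ divides $\prod_vc_v(A)\cdot\Sha_\an(A/K)$, and hence divides $[A(K):\OO_fy]^2$.
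\end{cor}

\begin{proof}
We use the usual visibility argument (cf.~\cite[Thm.~3.1]{AS}). Put $t=|A(K)[\mathfrak a]|$. The Kummer classes of $B$ form a subgroup of $H^1(K,B[\mathfrak b])=H^1(K,A[\mathfrak a])$ of order $r^\rho t$, and the kernel of $H^1(K,A[\mathfrak a])\to H^1(K,A)$ has order $rt$. So the order of the image of these classes in $H^1(K,A)$ is divisible by $r^{\rho-1}$. At $v\nmid r$ the classes are unramified, since $c_v(B)$ is prime to $r$, and the unramified subgroup of $H^1(K_v,A)$ has order $c_v(A)$. At $v\mid r$ the isomorphism extends to the finite flat models \cite[Cor.~3.3.6]{Ra}, so the classes die in $H^1(K_v,A)$. Thus $r^{\rho-1}$ divides $\prod_vc_v(A)\cdot|\Sha(A/K)|$. Now apply Theorem~\ref{thm:main}.
\end{proof}

Our second theorem concerns congruences between two forms of analytic rank one.

\begin{thm}\label{thm:cong}
Let $g$ be a newform of weight $2$ on $\Gamma_0(N')$ such that the prime factors of $N'$ split in $K$ and $L(g/K,s)$ has a simple zero at $s=1$. Let $\lambda\subset\OO_f$ and $\lambda'\subset\OO_g$ be primes above $p$. Suppose that $a_\ell(f)$ and $a_\ell(g)$ agree for almost all primes $\ell$, under some embeddings of the two residue fields in $\overline\F_p$. Suppose also that\\
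(a) $p$ splits in $K$ (which is automatic if $p\mid NN'$), or\\
(b) $p$ is odd and $A[\lambda]$ is irreducible.\\
Then $\delta_\lambda(f)=0$ if and only if $\delta_{\lambda'}(g)=0$.
\end{thm}

Case (a) allows $p=2$, additive reduction and Eisenstein primes.

\begin{cor}\label{cor:bsd}
In the situation of Theorem~\ref{thm:cong}, the $\lambda$-part of Conjecture~\ref{conj} holds for $f$ in each of the following cases:\\
(i) the Heegner point generates $B(K)\otimes_{\OO_g}\OO_{g,\lambda'}$ for some model $B$ of $g$;\\
(ii) $A_g$ is an elliptic curve, and it and its twist by $K$ satisfy the $p$-part of the BSD formula over $\Q$.
\end{cor}

\begin{proof}
In case (i) we have $\delta_{\lambda'}(g)\le0$ by (\ref{eq:delta}), so $\delta_{\lambda'}(g)=0$ by Theorem~\ref{thm:main}. In case (ii) we have $\delta_{\lambda'}(g)=0$ because the BSD formula is compatible with restriction of scalars and isogeny.
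\end{proof}

According to \cite[Thm.~1.1]{OA}, every elliptic curve over $\Q$ of analytic rank at most one satisfies the BSD formula. Granting this, (ii) applies whenever $g$ has rational coefficients. None of our proofs uses the results of \cite{OA}.

We are not able to prove the opposite inequality $\delta_\lambda(f)\le0$ in general, so Conjecture~\ref{conj} itself remains open for $d>1$. The earlier results in higher dimension that we know of all restrict the prime or allow an error term. The bound of Kolyvagin and Logachev \cite{KL} has an error term at finitely many primes, and that of Howard \cite{Ho2} assumes a large Galois image. Criteria for the vanishing of $\Sha(A/K)[\lambda]$ are given in \cite{KS} and \cite{MMZ}. For elliptic curves, Jetchev \cite{Je} improved Kolyvagin's bound by the contribution of one bad prime. The exact formula is known at odd primes of good reduction under various further hypotheses; see for example \cite{Zh}, \cite{JSW}, \cite{BSTW}. The idea of transporting a main conjecture along a congruence is due to Greenberg and Vatsal \cite{GV}; for anticyclotomic versions see \cite{LMX} and \cite{Ng}.

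The first step in the proof of both theorems is Proposition~\ref{prop:u}. It expresses $\delta_\lambda(f)$ as the valuation at the origin of a quotient $u$ of power series in two variables. We then show that $u$ is itself a power series, and that its reduction depends only on the residual representation. The variables come from characters ramified at moving auxiliary primes, in the limit along an ultrafilter. This device, and its use with determinants to reach exact valuations, appear for elliptic curves in \cite{OA} (see also \cite{BT}). Sequences of Kolyvagin primes were used by Sweeting \cite{Sw}, and our descent is modelled on Mazur-Rubin \cite{MR} and Howard \cite{Ho1}. At split primes we use the $p$-adic logarithms of \cite{BDP}, their congruences as in Kriz-Li \cite{KrL}, and the Selmer group of \cite{JSW}. At the other primes we use finite flat group schemes, and account for the Manin constant by a Selmer group that is unramified at $p$.

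\section{Proofs}\label{sec:proofs}

Fix a prime $\lambda$ above $p$. By Lemma~\ref{lem:order}, we may choose the model so that $H_1(A,\Z)$ is generated over $\OO_f$ by the image of $H_1(J,\Z)$. Let $\OO$ be the ring of integers of a finite extension of $\Q_{f,\lambda}$, with uniformizer $\varpi$ and residue field $\F$. Put $T=T_\lambda A\otimes\OO$ and $\bar T=T/\varpi T$. We take $\OO$ so large that the $G_K$-constituents of $\bar T$ are absolutely irreducible. A subscript $\OO$ denotes $\lambda$-adic completion followed by extension of scalars. Let $c\in\OO_{f,\lambda}$ generate the annihilator of the $\lambda$-part of $\Lie\cA/\OO_f\partial$. Let $\delta$ be the expression (\ref{eq:delta}) computed with lengths over $\OO$; it is a positive multiple of $\delta_\lambda(f)$.

A polarization of degree prime to $p$ identifies $T$ with $T^*(1)$. The representation $T[1/p]$ is absolutely irreducible over $\Q$ by \cite{Ri1}. It remains so over $K$, because the twist of $f$ by $K$ has level $ND^2\ne N$. We write $\tau$ for complex conjugation and $\Fr$ for arithmetic Frobenius.

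\subsection{A deformation of $T$}

Let $\Sigma$ be a finite set of primes that split in $K$. We require it to contain the prime factors of $N$, and to contain $p$ if $p$ splits. For $\ell\in\Sigma$ choose a prime $\fl$ above $\ell$, dividing $\NN$ if $\ell\mid N$; for $\ell=p$ we call it $\pp$. Put
\[
\cE_\ell(X)=1-a_\ell X/\ell+\epsilon_\ell X^2/\ell,
\]
where $\epsilon_\ell=0$ if $\ell\mid N$ and $\epsilon_\ell=1$ otherwise. Let $h_K$ be the class number, and let $\beta_\ell$ be the quotient of a generator of $\fl^{h_K}$ by its conjugate.

\begin{lem}\label{lem:sigma}
There is $\sigma_0\in G_{K(\mu_{p^\infty})}$ whose eigenvalues on $T$ are not roots of unity, and which moves some $p$-power root of $\beta_\ell$ for every $\ell\in\Sigma$. One $\sigma_0$ can be chosen for two newforms at once.
\end{lem}

\begin{proof}
The Zariski closure of the image of $G_K$ has identity component $\mathrm{GL}_2$ or a maximal torus \cite{Ri1}. By irreducibility and taking commutators, that of $G_{K(\mu_{p^\infty})}$ has identity component $\mathrm{SL}_2$ or a maximal torus of $\mathrm{SL}_2$. So on a small open subgroup of $G_{K(\mu_{p^\infty})}$ the level sets of the trace are nowhere dense, and only finitely many of them have to be avoided. Since $\beta_\ell$ is not a root of unity, its Kummer homomorphism $G_{K(\mu_{p^\infty})}\to\Z_p(1)$ is non-zero, and its kernel is nowhere dense too.
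\end{proof}

Let $a\ne2$ be the trace of $\sigma_0$ on $T$. For $i\ge1$ and $j=1,2$, choose distinct primes $q_{j,i}\notin\Sigma$, split in $K$, with a Frobenius element that agrees with $\sigma_0$ on $T/p^i$ and on the $p^i$-th roots of $1$ and of the $\beta_\ell$. For $q=q_{j,i}$, raising to the power $h_K$ maps $\Gal(K[q]/K)$ into $\Gal(K[q]/K[1])\cong\F_q^\times$. Compose this with a surjection onto $\Z/p^i$, and call the result $\log_{j,i}$. Let $\Lambda=\OO[[t_1,t_2]]$, with maximal ideal $\m$ and fraction field $Q$, and put
\[
\chi_i=(1+t_1)^{\log_{1,i}}(1+t_2)^{\log_{2,i}}:G_K\to(\Lambda/\m^i)^\times .
\]

Fix a non-principal ultrafilter $\mathcal U$ on the indices $i$. Limits, and the phrase ``for most $i$'', refer to $\mathcal U$. By passing to the limit, the group $\Gamma=\prod_iG_K$ acts on $T$ and has a character $\chi=\lim\chi_i$ with values in $(1+t_1)^{\Z_p}(1+t_2)^{\Z_p}$. We treat the sequence $q_j=(q_{j,i})_i$ as a single prime, whose two places have decomposition groups in $\Gamma$. The following properties are immediate.
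\begin{itemize}
\item We have $\chi(\tau\sigma\tau)=\chi(\sigma)^{-1}$.
\item An element $s_j$ of inertia at $q_j$ acts trivially on $T$ and has $\chi(s_j)=(1+t_j)^{h_K}$. Modulo any prime of $\Lambda$ of height at most one, $\chi(s_1)$ or $\chi(s_2)$ has infinite order.
\item Put $\gamma_v=\chi(\Fr_v)$. If $v$ lies above $\Sigma$, then $\gamma_v\ne1$, since $\log_{j,i}(\Fr_\fl)$ is a discrete logarithm of $\beta_\ell$. If $v\mid p$ and $p$ does not split, then $\gamma_v^2=1$, so $\gamma_v=1$.
\end{itemize}
Put $\cT=T\otimes\Lambda(\chi^{-1})$, and $T_Z=\cT\otimes_\Lambda Z$ for a $\Lambda$-module $Z$. Let $\iota$ be the involution of $\Lambda$ that inverts $1+t_1$ and $1+t_2$.

A \emph{Kolyvagin prime} is a sequence $\ell=(\ell_i)$ of primes other than $p$, inert in $K$, together with Frobenius elements $\Fr=(\Fr_i)$ in $G_\Q$ whose limit acts on $T$ as $\tau$ does. Then $\ell_i+1$ and $a_{\ell_i}$ tend to $0$ in $\OO$. The element $\phi_\ell=\Fr^2$ acts trivially on all ring class fields. Let $\sigma_\ell$ be a generator of tame inertia at $\ell$. From now on $n$ denotes a finite product of termwise distinct Kolyvagin primes, and $S$ is the set of places above $p$, $\Sigma$, $q_1q_2$ and $n$.

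Let $G=(G_i)$ be the sequence of Galois groups of $K$ with ramification restricted to $S$ (written $G_S$), or the sequence of decomposition groups at some $v\in S$ (written $K_v$). Using continuous cochains and ultraproducts, define
\[
C(G,\cT)=\varprojlim_r\ \prod\nolimits_{\mathcal U}
C^\bullet\big(G_i,\,T\otimes(\Lambda/\m^r)(\chi_i^{-1})\big).
\]
This is a complex of complete flat $\Lambda$-modules. Modulo $\m$ its cohomology is finite and lies in degrees $0,1,2$, because the number of places is bounded and $K$ is totally imaginary. Hence the complex is perfect. We put $H^*(G,T_Z)=H^*(C(G,\cT)\otimes Z)$, and define compactly supported cohomology $H_c^*$ by the usual cone. At a place $v$ that does not move with $i$, we recover ordinary local cohomology. The same definitions apply with $\chi$ in place of $\chi^{-1}$. They also apply to subquotients of $T$, and are exact in the subquotient.

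Local duality, Poitou-Tate duality, and invariance under adding a place to $S$ with the unramified condition each say that a natural map of complexes is a quasi-isomorphism \cite[Chs.~5 and~7]{Ne2}. They hold modulo $\m$, hence over $\Lambda$ by Nakayama's lemma, and hence after any base change. The Euler characteristic formulas carry over in the same way. If $Z$ is a localization of a quotient of $\Lambda$, then a $1$-cochain is determined by the function $\Gamma\to T_Z$ that it defines, so $H^1(G_S,T_Z)$ embeds in the abstract group cohomology $H^1(\Gamma,T_Z)$.

Conjugation by $\tau$ identifies the cohomology of the Cartier dual $T\otimes\Lambda(\chi)$ with that of $\cT$, interchanging $v$ and $\bar v$. We use this to regard $\cT$ as self-dual.

At a Kolyvagin prime the local action on $\cT$ is trivial, and $\xi\mapsto(\xi(\phi_\ell),\xi(\sigma_\ell))$ identifies $H^1(K_\ell,T_Z)$ with $T_Z\oplus T_Z$. The \emph{unramified} condition $\xi(\sigma_\ell)=0$ and the \emph{transverse} condition $\xi(\phi_\ell)=0$ are both self-dual. This holds for $p=2$ as well, since $\mu_{2p^r}\subset K_{\ell_i}$ for most $i$.

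\subsection{Local conditions}

A \emph{test ring} $R$ is either the localization $\Lambda_\PP$ at a prime of height one, or the quotient $\OO=\Lambda/\fo$, where $\fo=(t_1,t_2)$. We write $\ord$ and $\len$ for the valuation of $R$ and the length over $R$.

Suppose that $v$ lies above $\Sigma$. Let $L_j$ be the layers of the unramified $\Z_p$-extension of $K_v$, and $\Lambda_v$ its Iwasawa algebra over $\OO$. Since $\gamma_v\ne1$, the map $\Lambda_v\to\Lambda$ sending $\Fr_v$ to $\gamma_v$ is flat. By Shapiro's lemma, $H^1(K_v,\cT)=\varprojlim H^1(L_j,T)\otimes_{\Lambda_v}\Lambda$. Put
\[
Y_v=\varprojlim A(L_j)_\OO,\qquad U_v=Y_v\otimes_{\Lambda_v}\Lambda\subseteq H^1(K_v,\cT).
\]
If moreover $v\mid p$, choose trace compatible generators $\nu_j$ of normal integral bases of the $L_j$, and put $e_v=(\exp(p^2\nu_j\partial))_j\in U_v$. If $v\mid p$ and $p$ does not split, put $U_v=A(K_v)_\OO\otimes_\OO\Lambda$.

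For a test ring $R$ and $v\in S$ not dividing $n$, define $U_v(R)\subseteq H^1(K_v,T_R)$ as follows. If $v\nmid p$, it is the whole group. If $v\mid p$, it is $U_v\otimes R$ for $R=\Lambda_\PP$, and $A(K_v)_\OO$ for $R=\OO$.

\begin{lem}\label{lem:local}
For such $v$ and $R$ we have $H^0(K_v,T_R)=0$, and $H^1(K_v,T_R)/U_v(R)$ is torsion-free. Over the fraction field of $R$, the spans of $U_v(R)$ and $U_{\bar v}(R)$ are exact annihilators. If $R=\Lambda_\PP$, then
\[
\begin{aligned}
\len U_v(R)&=0 &&\text{for } v\mid q_1q_2,\\
\len U_v(R)&=\ord\cE_\ell(\gamma_v)&&\text{for } v\mid\ell\in\Sigma,\ \ell\ne p,\\
\len\big(U_v(R)/Re_v\big)&=\ord\big(p^2c\,\cE_p(\gamma_v)\big)&&\text{for } v\mid p\in\Sigma,
\end{aligned}
\]
and in the first case the local complex is acyclic. If $R=\OO$, the same formulas hold after adding $\ord(a-2)$ in the first case and $\len(\Phi_v)_\OO$ in the other two.
\end{lem}

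\begin{proof}
The decomposition group has no invariants in $T$, hence none in $\cT$. By duality $H^2$ is torsion, and $H^1$ has rank $2[K_v:\Q_p]$ if $v\mid p$ and rank $0$ otherwise.

Let $v\mid q_j$, and let $k$ be the residue field of $\PP$. If $H^0(K_v,T_k)\ne0$, then $\PP$ divides $(1+t_j)^{h_K}-1$, and $\chi(\Fr_v)$ is an eigenvalue of $\sigma_0$ modulo $\PP$. Setting the other variable equal to zero shows that this eigenvalue is a root of unity, which is false. So $H^0$ vanishes over $k$. Then so do $H^2$ and $H^1$, by duality and the Euler characteristic. For $R=\OO$, the group $H^1$ consists of unramified classes and equals $T/(\sigma_0-1)T$, which has length $\ord(a-2)$.

Let $v\mid\ell\in\Sigma$, and let $k_j$ be the residue field of $L_j$. The group $\cA^0_{\F_\ell}$ is an abelian variety, a torus or unipotent, according as $\ord_\ell N$ is $0$, $1$ or larger. We claim that the characteristic ideal of $\varprojlim\cA^0(k_j)_\OO$ is generated by $\ell\cE_\ell(\Fr_v)$, and that $\cA^0(\F_\ell)_\OO$ has length $\ord(\ell\cE_\ell(1))$. In the first two cases, $\cA^0(k_j)_\OO=T^0/(\Fr^{p^j}-1)T^0$, where $T^0$ is the Tate module of $\cA^0(\overline\F_\ell)$ over $\OO$. The eigenvalues of Frobenius on $T^0$ are the roots of $\ell\cE_\ell(X)$ that are units, and the claim follows. In the unipotent case there is nothing to prove unless $\ell=p$. Then the $\lambda$-part of $\cA^0_{\F_p}$ is a successive extension of $[\Q_{f,\lambda}:\Q_p]$ additive groups, as its Lie algebra shows. So it contributes $p=p\cE_p$, as claimed.

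For $\ell\ne p$ we have $H^1(L_j,T)=A(L_j)_\OO$, and the kernel of reduction contributes nothing. For $\ell=p$, the kernel of reduction modulo the span of $e_v$ is an extension of $\Lambda_v/p$ by $\Lambda_v/c$ in the limit, and of $\OO/p$ by $\OO/c$ over $K_v$. The component groups are bounded, so they contribute only for $R=\OO$. This proves the formulas.

Finally let $v\mid p$. By Tate duality the Kummer images annihilate each other, and they have half the rank. The quotient $H^1(L,T)/A(L)_\OO$ is dual to $A(L)_\OO\otimes\Q_p/\Z_p$, so it is torsion-free over $\OO$. If $p$ splits, the exponential embeds the limit of these quotients over $L=L_j$ in the dual of $\bigcup_j\OO_{L_j}\otimes\OO\otimes\Q_p/\Z_p$, which is free over $\Lambda_v$. This gives the torsion-freeness.
\end{proof}

\subsection{Heegner classes}

\begin{lem}\label{lem:kappa}
There are classes $\kappa_n\in H^1(G_S,\cT)$ such that\\
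(i) the image of $\kappa_1$ for $R=\OO$ is the Kummer class of $(a-2)^2y$;\\
(ii) $\loc_v\kappa_n\in U_v$ for $v\mid p$;\\
(iii) $\kappa_{n\ell}(\phi_\ell)=0$ and $\kappa_{n\ell}(\sigma_\ell)=(\tau\otimes1)\,\kappa_n(\phi_\ell)$.
\end{lem}

\begin{proof}
We use Kolyvagin's construction in a form that needs no hypothesis on torsion (cf.~\cite[\S5]{Ne1}). Fix $r$. We work at an index $i$ for which $2p^r$ divides $\ell+1$ and $a_\ell$ in $\OO$ for all the Kolyvagin primes involved, and drop $i$ from the notation. Put $K'=K[q_1q_2]$ and
\[
z_n=\pi\big((x_{q_1q_2n})-(\infty)\big)\in A(\overline K)\otimes_{\OO_f}\OO .
\]
The group $G_n=\Gal(K[q_1q_2n]/K')$ is the product of the cyclic groups $\langle\sigma_\ell\rangle$ of order $\ell+1$. Let $N_\ell$ be the norm of $\langle\sigma_\ell\rangle$. We have the standard relations (\cite[Prop.~3.10]{Da}, \cite[Prop.~3.7]{Gr})
\[
\mathrm{Tr}_{K'/K}z_1=(a_{q_1}-2)(a_{q_2}-2)y,\qquad N_\ell z_{n\ell}=a_\ell z_n,\qquad z_{n\ell}\equiv\Fr\,z_n,
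\]
the last one modulo every prime above $\ell$. Put $D_\ell=\sum_{j=1}^{\ell}j\sigma_\ell^j$ and $D_n=\prod_{\ell\mid n}D_\ell$, so that $(\sigma_\ell-1)D_\ell=\ell+1-N_\ell$. For $\ell\mid n$ define
\[
b_n(\sigma_\ell)=D_{n/\ell}\Big(\frac{\ell+1}{p^r}\,z_n-\frac{a_\ell}{p^r}\,z_{n/\ell}\Big).
\]
The norm relations give $N_\ell b_n(\sigma_\ell)=0$ and $(\sigma_{\ell'}-1)b_n(\sigma_\ell)=(\sigma_\ell-1)b_n(\sigma_{\ell'})$. So $b_n$ extends to a cocycle on $G_n$, and $p^rb_n(\sigma)=(\sigma-1)D_nz_n$. Choose $\tilde z$ with $p^r\tilde z=D_nz_n$. Then
\[
\xi_n(\sigma)=(\sigma-1)\tilde z-b_n(\sigma)
\]
is a cocycle on $G_{K'}$ with values in $T/p^r$, unramified outside $S$. Since $\chi_i$ is trivial on $G_{K'}$, we can corestrict $\xi_n\otimes1$ to $K$ with coefficients in $T\otimes(\Lambda/\m^r)(\chi_i^{-1})$. These classes are compatible as $r$ varies, and they define $\kappa_n$. Part (i) is clear.

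At a place above $p$, the image of $\xi_n$ in the cohomology of $A$ is $-b_n$, which is unramified. It is therefore killed by the order of the geometric component group. So a fixed multiple of $\loc_v\kappa_n$ is, modulo each $\m^r$, a combination of corestrictions of Kummer classes from completions of $K'$. If $p$ splits, these completions contain any given $L_j$ for most $i$. In either case the multiple lies in $U_v$ by compactness. Now (ii) follows from the torsion-freeness in the proof of Lemma~\ref{lem:local}.

For (iii), reduce modulo the chosen prime above $\ell$; this is injective on $T/p^r$. Let $z$ be the reduction of $D_nz_n$, so that $\Fr^2z=z$. The relation $\Fr^2-a_\ell\Fr+\ell=0$ and the congruence above give
\[
\xi_n(\phi_\ell)=\frac{a_\ell\Fr-(\ell+1)}{p^r}\,z,\qquad
\xi_{n\ell}(\sigma_\ell)=\frac{a_\ell-(\ell+1)\Fr}{p^r}\,z=\Fr\,\xi_n(\phi_\ell).
\]
Likewise $\xi_{n\ell}(\phi_\ell)=\frac{\ell(\ell+1)}2\Fr\,\xi_n(\phi_\ell)=0$. The same holds for the classes built from any $G_K$-conjugate of the system of points. As the place $\ell$ of $K$ splits completely in $K'$, part (iii) follows by summing over conjugates.
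\end{proof}

We will also need a parametrization with the Euler factors at $\Sigma$ removed. Let $N_\Sigma=\prod_{\ell\in\Sigma}\ell$. Let $M$ be a multiple of $NN_\Sigma^2$ whose prime factors lie in $\Sigma$. Write $V_m:X_0(M)\to X_0(N)$ for the degeneracy map $q\mapsto q^m$. Expand $\prod_{\ell\in\Sigma}(\ell-a_\ell V_\ell+\epsilon_\ell V_{\ell^2})$ formally as $\sum\alpha_mV_m$, and define $\psi:X_0(M)\to A$ by $\psi(x)=\sum\alpha_m\pi((V_mx)-(\infty))$. Its formal logarithm at $\infty$ is
\begin{equation}\label{eq:qexp}
\log\psi=N_\Sigma\, G_f(q)\,\partial,\qquad G_f(q)=\sum_{(m,N_\Sigma)=1}\frac{a_m}{m}\,q^m .
\end{equation}
Let $x_n'$ be the Heegner point of conductor $q_1q_2n$ on $X_0(M)$ defined by the primes $\fl$. By the theory of complex multiplication, dividing by the $\fl$-torsion has the effect of $\Fr_\fl$. Hence
\begin{equation}\label{eq:psi}
\psi(x_n')=N_\Sigma\prod_{\ell\in\Sigma}\cE_\ell(\Fr_\fl)\,z_n .
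\end{equation}
So the construction above, applied to the points $\psi(x'_n)$, gives $N_\Sigma\prod_\ell\cE_\ell(\gamma_\fl)\,\kappa_n$.

\subsection{The element $u$}

A submodule of a local $H^1$ defines a local condition for a Selmer complex: take all $0$-cochains, and the $1$-cocycles whose class lies in the submodule. For a test ring $R$, let $C_n(R)$ be the Selmer complex given by the $U_v(R)$ and the transverse conditions at $n$. Then $H_n=H^1(C_n(R))$ is the Selmer group, and it contains $\kappa_n$. The module $X_n=H^2(C_n(R))$ is the quotient of $H^2_c(G_S,T_R)$ by the images of the local conditions. By Lemma~\ref{lem:local} and duality,
\[
\Hom(X_n,R)=H_n/(H_n)_\tor,\qquad \len H^3(C_n(R))=\len (H_n)_\tor .
\]

If $R=\Lambda_\PP$ has residue field $k$, then $H^0(G_S,T_k)=0$ because of $s_1$ or $s_2$. So $H_n$ is free, and $X_n\otimes k$ is dual to the Selmer group $\bar H_n\subseteq H^1(G_S,T_k)$ for the reductions of the local conditions. These reductions are again self-dual, and $H_n\otimes k$ embeds in $\bar H_n$.

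If $R=\OO$, the condition at $q_1q_2$ is the unramified one. So $H_1=A(K)_\OO$, and $X_1$ is the dual of the usual $\lambda^\infty$-Selmer group with scalars extended to $\OO$. In particular $\len(X_1)_\tor=\len\Sha(A/K)_\OO$.

When $\kappa_n$ is a basis of $H_n$ over the fraction field of $R$, we put
\[
\Delta_n(R)=2\len(H_n/R\kappa_n)-\len(X_n)_\tor .
\]
We call $n$ \emph{regular} if $\kappa_n$ is a basis of $H_n\otimes Q$, a condition that does not depend on $\PP$.

Let $\cC_n$ be the Selmer complex over $\Lambda$ with the following local conditions. At $n$ take the transverse condition. At $v\mid p$ take $\Lambda e_v[-1]$ if $p$ splits, and $U_v[-1]$ if it does not. At all other places take the zero complex. Then $\cC_n$ is perfect. If $n$ is regular, the cohomology of $\cC_n\otimes Q$ is $Q\kappa_n$ in degree $1$ and its dual in degree $2$. So $\kappa_n\otimes\kappa_n$ is a basis of $\det^{-1}(\cC_n\otimes Q)$. Let $\theta_n\in Q^\times$ be its coordinate with respect to a $\Lambda$-basis of $\det^{-1}\cC_n$. Define, up to a unit of $\Lambda$,
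\begin{equation}\label{eq:defu}
u_n=\varepsilon\,\theta_n\prod_{\ell\in\Sigma}\cE_\ell(\gamma_\fl)\,\cE_\ell(\gamma_\fl^{-1}),
\end{equation}
where $\varepsilon=p^4$ if $p$ splits and $\varepsilon=c^{-2}$ otherwise.

\begin{prop}\label{prop:u}
(i) If $n$ is regular and $\PP$ has height one, then $\ord_\PP u_n=\Delta_n(\Lambda_\PP)-2\ord_\PP c$.\\
(ii) The empty product $n=1$ is regular, $u_1$ is a unit in $\Lambda_\fo$, and $\ord u_1(0,0)=\delta$.
\end{prop}

\begin{proof}
Let $R$ be a test ring for which $\Delta_n(R)$ is defined. By the duality statements above, the coordinate of $\kappa_n\otimes\kappa_n$ in $\det^{-1}C_n(R)$ has valuation $\Delta_n(R)$. The cone of $\cC_n\otimes^{\mathbf L}R\to C_n(R)$ has cohomology only in degree $1$. There it is the sum of the modules whose lengths are listed in Lemma~\ref{lem:local}. So the coordinate in $\det^{-1}(\cC_n\otimes^{\mathbf L}R)$ has valuation $\Delta_n(R)$ minus the sum of these lengths. This proves (i).

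Over the residue field of $\fo$, the cohomology of $\cC_1$ has dimension one in degrees $1$ and $2$. So the localization of $\cC_1$ at $\fo$ is represented by a map $\Lambda_\fo\to\Lambda_\fo$. At $\fo$ the local complexes at $v\nmid p$ are acyclic, and $e_v$ generates $U_v$ when $p$ splits. Hence $\kappa_1$ lies in the kernel of this map. Since $\kappa_1$ is non-zero over the residue field, the map is zero, and $\kappa_1$ is a basis both of $H^1$ and of the dual of $H^2$. Thus $1$ is regular, $\theta_1$ is a unit in $\Lambda_\fo$, and $\theta_1(0,0)$ is the coordinate for $R=\OO$. There are four places above $q_1q_2$, so the first paragraph gives
\[
\ord u_1(0,0)=\Delta_1(\OO)-2\ord c-\sum_v\len(\Phi_v)_\OO-4\ord(a-2).
\]
By Lemma~\ref{lem:kappa}(i), this is $\delta$.
\end{proof}

Write $u=u_1$. \emph{To prove Theorem~\ref{thm:main} it suffices to show that $u\in\Lambda$}, that is, that $\ord_\PP u\ge0$ for every $\PP$ of height one. Once this is known, $\delta=0$ holds if and only if $u$ is a unit. So for Theorem~\ref{thm:cong} it will suffice to show that the elements $u$ for $f$ and $g$ generate the same ideal of $\Lambda/\varpi$.

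\subsection{Kolyvagin's descent}

\begin{lem}\label{lem:step}
If $n$ is regular and $\kappa_n(\phi_\ell)\ne0$, then $n\ell$ is regular, and $u_{n\ell}=u_n$ up to a unit.
\end{lem}

\begin{proof}
Let $R=\Lambda_\PP$. Let $H'$ and $X'$ be the modules obtained by allowing all of $H^1(K_\ell,T_R)$ at $\ell$. Evaluation at $\sigma_\ell$ gives an exact sequence
\[
0\to H_n\to H'\to T_R\to X_n\to X'\to0 .
\]
Let $b$ be the largest integer such that $\kappa_n(\phi_\ell)\in\PP^bT_R$. Pairing with $\kappa_n$ gives a map $X_n\to R$, whose composite with $T_R\to X_n$ has image $\PP^bR$. So $X'$ is torsion and $H'$ has rank two. By Lemma~\ref{lem:kappa}(iii), the classes $\kappa_n$ and $\kappa_{n\ell}$ are a basis of $H'\otimes Q$, and $n\ell$ is regular.

Put $j_0=\len(H_n/R\kappa_n)$ and $j=\len\big(H'/(R\kappa_n+R\kappa_{n\ell})\big)$, and let $Z$ be the cokernel of $H'\to T_R$. The torsion of $T_R/R\kappa_{n\ell}(\sigma_\ell)$ has length $b$, so $Z_\tor$ has length $b-(j-j_0)$. The map $X_n\to R$ has kernel $(X_n)_\tor$ and cokernel of length $j_0$. Its restriction to $Z$ has kernel $Z_\tor$ and cokernel of length $b$. Therefore
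\[
\len(X_n)_\tor-j_0=\len Z_\tor-b+\len X'=j_0-j+\len X',
\]
which says that $\Delta_n(R)=j-\len X'$. Exchanging the roles of $\sigma_\ell$ and $\phi_\ell$ gives the same value for $\Delta_{n\ell}(R)$. Now use Proposition~\ref{prop:u}(i).
\end{proof}

We call $n$ \emph{admissible} if it is reached from $1$ by steps as in Lemma~\ref{lem:step}. Then $n$ is regular and $u_n=u$ up to a unit.

\begin{lem}\label{lem:cheb}
Let $n$ be admissible, and let $k$ be the residue field of a prime of height one. Suppose given finitely many subspaces $\cS\subseteq H^1(G_S,W(\chi^{\pm1}))$, where each $W$ is a $G_K$-constituent of $T\otimes k$. There is a Kolyvagin prime $\ell$ such that $\kappa_n(\phi_\ell)\ne0$ and each of the maps $\cS\to W$, $\xi\mapsto\xi(\phi_\ell)$, has maximal rank. One $\ell$ can be chosen for two newforms at once.
\end{lem}

\begin{proof}
Let $\Gamma_0\subset\Gamma$ be the subgroup that kills $\chi$ and acts trivially on $T$ (on both lattices, if there are two newforms). We claim that for each $\cS$ the maps
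\[
\xi\mapsto\xi((\tau h)^2)=\xi(h)+\xi(\tau h\tau),\qquad h\in\Gamma_0,
\]
form a Zariski dense subgroup of $\Hom(\cS,W)$.

One of $s_1,s_2$, say $s$, acts on $W(\chi^{\pm1})$ by a scalar $\alpha$ of infinite order. It is central in $\Gamma/\Gamma_0$, so restriction to $\Gamma_0$ is injective on $\cS$. Let $Z\subseteq\Hom(\cS,W)^2$ be the Zariski closure over $\bar k$ of the group of pairs of evaluations at $h$ and at $\tau h\tau$. Conjugating $h$ by $s$ multiplies such a pair by $(\alpha,\alpha^{-1})$. So $Z$ is stable under $(x,x^{-1})$ for all $x\in\bar k^\times$. Sums of two such elements are dense in $\bar k^2$, hence $Z=Z_1\times Z_2$ with $Z_1$ and $Z_2$ linear. The space $Z_1$ is $\Gamma$-stable and its elements have no common kernel. As $W$ is absolutely irreducible, $Z_1$ is the whole space. This proves the claim.

Now take the closure of the image of $\Gamma_0$ in the product of the spaces $\Hom(\cS,W)$. Its identity component is irreducible and maps onto each factor. So some $h_0$ gives maximal rank for all $\cS$ at once. The claim holds over $Q$ as well, so the homomorphism $h\mapsto\kappa_n((\tau h)^2)$ is non-zero at some $h_1$. For two newforms one $h_1$ will do, since a group is not the union of two proper subgroups. For all but finitely many integers $m$, the element $h=h_0h_1^{pm}$ has both properties.

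Write $h=(h_i)$. At stage $i$ there are only finitely many cocycles unramified outside $S$ with values in subquotients of $T\otimes(\Lambda/\m^i)(\chi_i^{\pm1})$. By Chebotarev's theorem, choose a new prime $\ell_i$ with a Frobenius element equal to $\tau h_i$ on a finite Galois extension of $\Q$ that contains $K$ and splits all these modules and cocycles. Then $\xi(\phi_\ell)=\xi((\tau h)^2)$ for all the classes concerned.
\end{proof}

Let $k$ and $W$ be as in the lemma. Suppose given subspaces $\cF_v\subseteq H^1(K_v,W(\chi^{-1}))$ at the places of $S$ not dividing $n$. Let $\cS_n$ be the Selmer group that they define with the transverse conditions at $n$, and let $\cS_n^*$ be the dual Selmer group, with coefficients in $W^*(1)(\chi)$. Duality and the Euler characteristic formula give
\begin{equation}\label{eq:gw}
\dim\cS_n-\dim\cS_n^*=-\dim W+\sum_{v\nmid n}\big(\dim\cF_v-\dim H^0(K_v,W(\chi^{-1}))\big),
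\end{equation}
which does not depend on $n$. Suppose that evaluation at $\phi_\ell$ is surjective on $\cS_n^*$. By reciprocity, every class that satisfies the conditions of $\cS_n$ away from $\ell$ is then unramified at $\ell$. So $\cS_{n\ell}$ is the kernel of evaluation at $\phi_\ell$ on $\cS_n$. Thus, for $\ell$ chosen by Lemma~\ref{lem:cheb},
\[
\dim\cS_n^*\ge\dim W\quad\Longrightarrow\quad\dim\cS_{n\ell}=\max(0,\ \dim\cS_n-\dim W).
\]
Fix finitely many such Selmer structures, start from any admissible $n$, and keep adding primes chosen by Lemma~\ref{lem:cheb} for all of them and their duals. We conclude the following.
\begin{itemize}
\item[(A)] If $\dim\cS_n^*-\dim\cS_n\ge\dim W$, then $\cS_n$ becomes zero and stays zero.
\item[(B)] If $\dim W=1$, then at some step one of $\cS_n$ and $\cS_n^*$ is zero.
\item[(C)] If $T\otimes k$ is irreducible over $K$, then at some step $\dim\bar H_n=1$.
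\end{itemize}
For (C), note that the dimension drops by two as long as it is at least two, and that it is never zero because $X_n$ has rank one. Since (A) persists, we can arrange it together with either (B) or (C).

If $\dim\bar H_n=1$, then $X_n$ is free over $R=\Lambda_\PP$, and Proposition~\ref{prop:u}(i) gives
\begin{equation}\label{eq:core}
\ord_\PP u=2\len(H_n/R\kappa_n)-2\ord_\PP c .
\end{equation}
If $\PP\ne(\varpi)$, then (C) applies and $c$ is a unit at $\PP$. So $\ord_\PP u\ge0$.

It remains to treat $\PP=(\varpi)$, and from now on $k$ is its residue field. For $v$ above $\Sigma$, the image of $\gamma_v$ in $k$ is transcendental over $\F$. So at all split places of $S$ the groups $H^0$ and $H^2$ vanish for every subquotient of $T_k$, and so does $H^1$ if $v\nmid p$.

When proving Theorem~\ref{thm:cong}, we embed both coefficient rings in one $\OO$ compatibly with the congruence. We use the same $\Sigma$, $\fl$, $M$, $\chi$ and Kolyvagin primes for $f$ and $g$, as Lemmas~\ref{lem:sigma} and~\ref{lem:cheb} allow. The two residual representations have the same semisimplification, so $a_m(f)\equiv a_m(g)\pmod\varpi$ for all $m$ prime to $pN_\Sigma$.

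\subsection{The case where $p$ splits in $K$}

\begin{lem}\label{lem:log}
There is $\cL_n\in\Lambda$ such that
\[
p^2\prod_{\ell\in\Sigma}\cE_\ell(\gamma_\fl)\cdot\loc_\pp\kappa_n=\cL_n\,e_\pp\quad\text{in } U_\pp[1/p].
\]
In the situation of Theorem~\ref{thm:cong}, the elements $\cL_n$ for $f$ and $g$ are congruent modulo $\varpi$.
\end{lem}

\begin{proof}
Consider the non-supersingular locus of the component of $X_0(M)_{\F_p}$ through $\infty$. It is affine and irreducible, and $X_0(M)$ is smooth over $\Z_p$ along it. Its non-cuspidal points are those where the $p$-part of the level structure is of multiplicative type \cite[Ch.~13]{KM}. Let $\cR$ be the ring of the formal completion along this locus. For every $r$, the $q$-expansion map $\cR/p^r\to(\Z/p^r)[[q]]$ is injective. By the N\'eron property, $\psi$ defines a point of $\cA(\cR)$.

As $p\in\Sigma$, the series $G_f(q)$ in (\ref{eq:qexp}) is $p$-integral. So $p^2\psi$ is trivial modulo $p^2$ over $\Z_p[[q]]$, and hence over $\cR$. It is therefore the exponential of an element of $p^2\Lie\cA\otimes\cR$. After extension of scalars to $\OO$ this element is $p^2N_\Sigma G\,\partial$, where $G$ has $q$-expansion $G_f(q)$. By the injectivity above, $G$ lies in $\cR\otimes\OO$, and the functions $G$ for $f$ and $g$ are congruent modulo $\varpi$.

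Now work at a fixed $r$ and $i$, as in Lemma~\ref{lem:kappa}. At every place above $\pp$ the point $x_n'$ reduces into our locus, because the $\pp$-power torsion of its elliptic curve is of multiplicative type there. So we get an element
\[
w_n=G(x_n')\in B_n:=\OO_{K[q_1q_2n]}\otimes_{\OO_K}\OO_{K,\pp}\otimes_{\Z_p}\OO
\]
with $p^2\psi(x'_n)=\exp(p^2N_\Sigma w_n\partial)$. The $w_n$ satisfy the same relations under $N_\ell$ as the $z_n$. Since $\pp$ is unramified, $B_n$ is free over $\OO[G_n]$. So $D_nw_n=w'+p^rw''$, with $w'\in B_1$ unique modulo $p^r$. As $B_n$ is torsion-free, the cocycle $b_n$ built from the $w_n$ is the coboundary of $w''$. Hence, above $\pp$, the class $\xi_n$ built from the points $p^2\psi(x'_n)$ is the Kummer class of $\exp(p^2N_\Sigma w'\partial)$.

Its corestriction is $N_\Sigma\Theta(w')e_\pp$, where $\Theta:B_1\to\Lambda/\m^r$ is defined as follows. On the factor of $B_1$ at the chosen place, take the trace to a layer $L_j$ through which $\chi\bmod\m^r$ factors, and send $\sigma\nu_j$ to $\chi(\sigma)$. Extend by $\Theta(\sigma w)=\chi_i(\sigma)\Theta(w)$. The map $\Theta$ is $\OO$-linear and does not depend on the newform. In view of (\ref{eq:psi}), we may take $\cL_n=\lim\Theta(w')$.
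\end{proof}

Let $\cB_n$ be the Selmer complex over $\Lambda$ with the zero condition at the primes $\fl$ for $\ell\in\Sigma$, the transverse condition at $n$, and no condition elsewhere. It is defined for subquotients of $T$ as well, and is exact in them.

\begin{lem}\label{lem:acyclic}
There is an admissible $n$ such that, for every constituent of $\bar T$, the complex $\cB_n$ becomes acyclic over $k$.
\end{lem}

\begin{proof}
Since $\bar T$ is unramified at the primes dividing $D$, the groups $G_K$ and $G_\Q$ have the same image on it. Suppose first that $\bar T$ is reducible. For one of its characters, let $\cS_n$ be the Selmer group that is zero at $\pp$ and unrestricted at $\bar\pp$. Conjugation by $\tau$ identifies $\cS_n^*$ with the same group for the other character. By (\ref{eq:gw}) the two have equal dimension, so by (B) we can make both vanish. They and their duals are the cohomology groups in question.

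Suppose that $\bar T$ is irreducible. By (\ref{eq:gw}), (A) and (C), we can arrange that $\dim\bar H_n=1$ and that no non-zero class of $\bar H_n$ vanishes at both $\pp$ and $\bar\pp$. Conjugation by $\tau$ followed by $\iota$ is a semilinear automorphism of $\bar H_n$ that exchanges these two places. So localization at $\pp$ is non-zero on $\bar H_n$. It is then an isomorphism onto the local condition at $\pp$, which is a line, and the same holds at $\bar\pp$. By reciprocity, a class that is zero at $\pp$ and transverse at $n$ satisfies the local condition at $\bar\pp$. It thus lies in $\bar H_n$, and is zero. So $H^1(\cB_n\otimes k)=0$, and $H^2$ is its dual.
\end{proof}

Fix such an $n$. Then $\cB_n\otimes Q$ is acyclic, so $\loc_\pp\kappa_n$ is not torsion. The determinant of $\cB_n$ gives an element $\ch\cB_n\in Q^\times/\Lambda^\times$, whose valuation at each $\PP$ is $\sum_j(-1)^j\len H^j(\cB_n\otimes\Lambda_\PP)$.

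Let $R=\Lambda_\PP$ for any $\PP$ of height one, and put $U=\bigoplus_{\ell\in\Sigma}U_\fl(R)$. Let $C'$ be the complex obtained from $C_n(R)$ by dropping the conditions at the primes $\bar\fl$. By Lemma~\ref{lem:local} and local duality, there are exact triangles
\[
\cB_n\otimes R\to C'\to U[-1],\qquad C_n(R)\to C'\to\mathrm{RHom}(U,R)[-1].
\]
The boundary map $\Hom(U,R)\to X_n$ is adjoint to the localization $H_n\to U$. Taking lengths gives
\[
\ord_\PP\ch\cB_n=2\len(U/R\loc\kappa_n)-\Delta_n(R).
\]
By Lemmas~\ref{lem:local} and~\ref{lem:log}, the Euler factors cancel and $\len(U/R\loc\kappa_n)=\ord_\PP(c\,\cL_n)$. Comparing with Proposition~\ref{prop:u}(i), we find that up to a unit of $\Lambda$,
\begin{equation}\label{eq:bdp}
u=\cL_n^2/\ch\cB_n .
\end{equation}
By Lemma~\ref{lem:acyclic} the denominator is a unit at $(\varpi)$. Hence $u\in\Lambda$, and Theorem~\ref{thm:main} holds in this case.

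Determinants commute with base change and are multiplicative in exact sequences. So the reduction of $\ch\cB_n$ modulo $\varpi$ is, up to a unit of $\Lambda/\varpi$, the product of the corresponding elements for the constituents of $\bar T$. It is therefore the same for $f$ and $g$. So is the reduction of $\cL_n$, by Lemma~\ref{lem:log}. Now (\ref{eq:bdp}) proves Theorem~\ref{thm:cong} under hypothesis (a).

\subsection{The case where $p$ does not split in $K$}

Here $p\nmid N$. Let $v$ be the place above $p$, and put $R=\Lambda_{(\varpi)}$.

\begin{lem}\label{lem:manin}
The $G_\Q$-module $T/cT$ is unramified at $p$, and $\kappa_n\bmod c$ vanishes on inertia at $v$.
\end{lem}

\begin{proof}
By the $q$-expansion principle, $d/dq$ generates the Lie algebra of $J$ over $\Z_p$ as a Hecke module. So the quasi-homomorphism $c^{-1}\pi:J[p^\infty]^0\to A[\lambda^\infty]^0$ of connected $p$-divisible groups over $\Z_p$ has integral derivative. For every $p$, such groups embed fully faithfully in the category of pairs $(\mathbf M,\mathbf L)$, where $\mathbf M$ is the Dieudonn\'e module and $\mathbf L\subseteq\mathbf M$ is the module of invariant differentials; moreover $\mathbf L/p\mathbf L=\mathbf M/F\mathbf M$ \cite[Ch.~IV, \S1]{Fo}. As $F$ is topologically nilpotent, $\mathbf L$ generates $\mathbf M$ under $F$. So $c^{-1}\pi$ is a homomorphism, and $\pi$ maps the Tate module of $J[p^\infty]^0$ into $cT$.

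Let $\sigma$ lie in an inertia group at $p$, and let $x$ be a point of $J$ such that $\sigma$ fixes $p^rx$. Then $(\sigma-1)x$ is a $p^r$-torsion point that reduces to zero, so its image in $T/p^r$ is a multiple of $c$. Applying this to torsion points gives the first assertion, since the image of $T_pJ$ generates $T$. Applying it to $p^r$-th roots of the derived Heegner divisors gives the second, since $b_n$ vanishes on inertia above $p$.
\end{proof}

For a constituent $W$ of $T\otimes k$, take the unramified condition at $v$. Then the right side of (\ref{eq:gw}) is $-\dim W$. By (A), we may assume that all these unramified Selmer groups vanish. We claim that we can also arrange that $\dim\bar H_n=1$.

If $\bar T$ is irreducible over $K$, this is (C). Otherwise there is an exact sequence $0\to W_1\to\bar T\to W_2\to0$ with characters $W_1$ and $W_2$ that are Cartier dual to each other. Let $\cF_1$ be the inverse image, and $\cF_2$ the image, of the Kummer subspace of $H^1(K_v,\bar T)$. They are exact annihilators of each other.

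The module $\bar T$ is the generic fibre of a finite flat group scheme $\cG$ coming from $\cA$, and the Kummer subspace is the flat cohomology group $H^1(\OO_{K,v},\cG)$. Let $\cG_1$ be the closure of $W_1$, and put $\cG_2=\cG/\cG_1$. For a finite flat group scheme over $\OO_{K,v}$, the group $H^2$ vanishes, $H^1$ injects into Galois cohomology, and $|H^1|\ge|H^0|$ \cite[III.1.1 and III.1.14]{Mi}. Hence $\cF_j\supseteq H^1(\OO_{K,v},\cG_j)$, and $\dim\cF_j\ge\dim H^0(K_v,W_j)$.

Let $\cS_{n,j}$ be the Selmer group of $(W_j\otimes k)(\chi^{-1})$ for $\cF_j\otimes k$. The involution $\iota$ shows that each of these two groups has the dimension of the dual Selmer group of the other. Applying (\ref{eq:gw}) to both, we see that their dimensions differ by at most one. By (B), we reach an $n$ with
\[
1\le\dim\bar H_n\le\dim\cS_{n,1}+\dim\cS_{n,2}\le1 .
\]
This proves the claim. Fix such an $n$.

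By Lemma~\ref{lem:manin}, the image of $\kappa_n$ in $H^1(G_S,T_R/c)$ vanishes on inertia at $v$ and on the $\phi_\ell$ for $\ell\mid n$. These elements act trivially on $T_R/c$, so the vanishing conditions pass to submodules and quotients. The corresponding Selmer groups of all the constituents are zero, and by d\'evissage so is the image of $\kappa_n$. Since $H_n$ is saturated in $H^1(G_S,T_R)$, we get $\kappa_n\in cH_n$. By (\ref{eq:core}), $\ord_{(\varpi)}u\ge0$. This completes the proof of Theorem~\ref{thm:main}.

Finally, assume hypothesis (b) of Theorem~\ref{thm:cong}. Since $p$ is odd, $\det\bar T$ is ramified at $p$. So $c$ is a unit for both forms, by Lemma~\ref{lem:manin}. Any isomorphism $\bar T_f\cong\bar T_g$ of $G_\Q$-modules extends to the finite flat models over $\Z_p$ \cite[Cor.~3.3.6]{Ra}. It therefore matches the Kummer subspaces at $v$, and identifies the two complexes $\cC_n\otimes^{\mathbf L}\Lambda/\varpi$. It also shows that $a_p(f)\equiv a_p(g)$, by the Eichler-Shimura relation.

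The map $J_0(M)\to A$ given by $\psi$ sends $d/dq$ to $N_\Sigma\partial$, which generates $(\Lie\cA)_\OO$. So the induced map of $p$-divisible groups is not divisible by $\lambda$. By Tate's full faithfulness theorem, $T_pJ_0(M)\to\bar T_f$ is non-zero, and likewise for $g$. By (\ref{eq:qexp}), both maps factor through the same quotient $T_pJ_0(M)\otimes_{\mathbf T}\F$. Here the Hecke algebra $\mathbf T$ of level $M$ maps to $\F$ by $T_m\mapsto a_m$ for $m$ prime to $N_\Sigma$, and $U_\ell\mapsto0$ for $\ell\in\Sigma$. Since $p\nmid2M$ and the representation is absolutely irreducible, this quotient has dimension two \cite[Thm.~5.2]{Ri2}. So it maps isomorphically onto both $\bar T_f$ and $\bar T_g$, and we identify them in this way.

Under this identification, the Kummer classes of the conjugates of $D_n\psi(x'_n)$ are the same for $f$ and $g$. By (\ref{eq:psi}), the classes $\prod_\ell\cE_\ell(\gamma_\fl)\,\kappa_n\in H^1(G_S,T_k)$ for $f$ and $g$ thus agree on the subgroup of $\Gamma$ that fixes $\bar T$ and the fields $K[q_1q_2n]$. Restriction to this subgroup is injective, because $s_1$ is central in the quotient and acts by a scalar other than $1$. So the two classes are equal.

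Since $\dim\bar H_n=1$, the complex $\cC_n\otimes R$ is represented by the zero map $R\to R$. So $\theta_n\bmod\varpi$ is the coordinate of the reduction of $\kappa_n\otimes\kappa_n$ in $\det^{-1}(\cC_n\otimes^{\mathbf L}\Lambda/\varpi)$. It follows that $\theta_n\prod_\ell\cE_\ell(\gamma_\fl)^2\bmod\varpi$ is the same for $f$ and $g$, up to a unit of $\Lambda/\varpi$. In $\Lambda/\varpi$, the elements $\cE_\ell(\gamma_\fl)$ and $\cE_\ell(\gamma_\fl^{-1})$ are unit multiples of the same power of $\gamma_\fl-1$. By (\ref{eq:defu}), the elements $u$ for $f$ and $g$ therefore generate the same ideal of $\Lambda/\varpi$. This completes the proof of Theorem~\ref{thm:cong}.

\end{document}
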